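\documentclass[aps,onecolumn,notitlepage]{revtex4-2}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newcommand{\cS}{\mathcal S}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cM}{\mathcal M}
\newcommand{\TT}{\mathbb T}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\bS}{\boldsymbol S}
\newcommand{\bn}{\boldsymbol n}
\newcommand{\be}{\boldsymbol e}
\newcommand{\bs}{\boldsymbol\sigma}
\newcommand{\Av}{\operatorname{Av}}

\begin{document}
\title{Ferromagnetic Ordering of Energy Levels in Two and More Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on every sufficiently large rectangle in $\ZZ^2$ with free boundary conditions, the lowest energy of the XXX Heisenberg ferromagnet at fixed total spin is a strictly decreasing function of the total spin. This holds over the whole range of total spins, and for every magnitude of the individual spins. For all boxes in $\ZZ^d$, free or periodic, the same ordering holds above a threshold that depends only on $d$. On any fixed connected graph, the number of exceptional levels is bounded uniformly over spins of comparable magnitudes. On a tree there are no exceptions once these spins are large.
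\end{abstract}
\maketitle

\section{Introduction and main result}

Lieb and Mattis \cite{LM} showed that in a bipartite Heisenberg antiferromagnet the lowest energy at total spin $S$ increases with $S$, starting from the spin of the ground state. Nachtergaele and Starr \cite{NS} proved the opposite monotonicity for ferromagnetic open chains with arbitrary spins and couplings. They conjectured it for all finite graphs, and singled out lattices of higher dimension. Here we prove it for large two-dimensional rectangles. In every dimension, we prove it with at most a bounded number of exceptional levels.

Consider a finite connected graph with vertex set $V$, couplings $J_{xy}>0$ on its bonds, and spins $\bS_x$ of magnitudes $s_x\in\{\frac12,1,\frac32,\dots\}$. With the normalization of \cite{NS}, the Hamiltonian is
\begin{equation}
H=\sum_{\langle xy\rangle}J_{xy}\,(1-\bn_x\cdot\bn_y),\qquad \bn_x=\bS_x/s_x .
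\label{ham}
\end{equation}
The admissible total spins are $S_{\min},S_{\min}+1,\dots,\cS$, where $\cS=\sum_xs_x$. Throughout, total spins are understood to be admissible. Let $E(H,S)$ be the lowest eigenvalue of $H$ at total spin $S$. We call $S$ \emph{ordered} if
\[
E(H,S)<E(H,S')\qquad\text{for all } S'<S .
\]
Strict ferromagnetic ordering of energy levels (FOEL) is the statement that every $S$ is ordered.

By a \emph{box} we mean $V=\prod_{k=1}^d\{1,\dots,L_k\}$ with $L_1\geq\dots\geq L_d$, nearest-neighbor couplings $J_{xy}=1$, and equal spins $s_x=s$. The boundary conditions are free or, if $L_d\geq3$, may be periodic.

\begin{thm}\label{thm:box}
For each $d$ there are constants $S_0$ and $L_0$, depending only on $d$, such that the following holds for every $s$.

(a) On every box, free or periodic, each total spin $S\geq S_0$ is ordered.

(b) Strict FOEL holds on every free box with $L_1\geq L_0$, provided that $d\leq2$ or $L_3\leq L_1/L_0$.
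\end{thm}

Part (b) covers all but finitely many rectangles in $\ZZ^2$, including long ladders. It also covers thin slabs in any dimension.

FOEL was first proved for the spin-$\frac12$ chain in \cite{NSS04}. Beyond open chains and explicitly solvable graphs \cite{Men}, the known results concern spins at a bounded distance from $\cS$. For $s_x=\frac12$, the theorem of Caputo, Liggett and Richthammer \cite{CLR} gives $E(H,\cS-1)\leq E(H,S)$ for all $S<\cS$, on every graph. The closest predecessor of Theorem \ref{thm:box} is due to Nachtergaele, Spitzer and Starr \cite{NSS15}. They showed that, for $s=\frac12$ and each fixed $n$, the spin $\cS-n$ is ordered on all sufficiently large free cubes. Theorem \ref{thm:box} passes from a bounded number of ordered levels to a bounded number of possible exceptions. In another direction, Alon \cite{Alon} recently obtained the ordering for spin $\frac12$ on all graphs up to a factor $|V|^{-3}$.

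Exceptions do occur. On the ring of six spins $\frac12$ the lowest singlet lies below the lowest triplet \cite{SST}, and numerically the same is true for even rings of up to twenty sites \cite{HST}. So the conjecture of \cite{NS} is false as stated, and the threshold in (a) cannot be dropped. Our second result limits the failure on an arbitrary graph.

\begin{thm}\label{thm:graph}
Fix a connected graph, its couplings, and a number $B\geq1$. Consider all spin magnitudes with $\max_xs_x\leq B\min_xs_x$.

(a) There is an $S_0$, independent of the $s_x$, such that each $S\geq S_{\min}+S_0$ is ordered.

(b) If the graph is a tree, strict FOEL holds whenever $\min_xs_x$ is large enough.
\end{thm}

The main step is to show that $S\mapsto E(H,S)$ has no local minima away from $\cS$, or at least no wide ones. A local minimum would yield, in the classical limit, a non-constant harmonic map into the sphere. A wide local minimum would yield a stable one. The geometry of the box excludes these maps.

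Several ingredients are borrowed. The trial states are those of the single-mode approximation, which was applied to rings in \cite{HST}. The bounds (\ref{path}) and (\ref{lower}) below are versions of estimates in \cite{CGS}. Testing stability with conformal vector fields goes back to Xin and Leung \cite{Xin,Leung}. The resulting conformality of stable maps into $S^2$ is known in the smooth setting \cite{BBB,Chen}, and the two-dimensional rigidity is a variant of a theorem of Lemaire \cite{Lem}. We prove the versions that we need.

\section{The Proof}

We argue by contradiction along sequences of models with $\cS\to\infty$. They are of two kinds.

(I) Boxes of fixed dimension and boundary condition, with $L:=L_1\to\infty$. The spin $s$ may vary arbitrarily. We put $h=L^2H/|V|$.

(II) A fixed graph with fixed couplings, with $s:=\min_xs_x\to\infty$ and $\max_xs_x\leq Bs$. We put $h=H$.

A sequence is \emph{special} if it is of kind (II) on a tree, or of kind (I) with free boundary conditions and either $d\leq2$ or $L_3/L\to0$. We suppress the index of the sequence and pass to subsequences freely. The positive constants $c,C$ do not depend on the index. Set
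\[
\hbar=1/\cS,\quad E(S)=E(h,S),\quad \Delta(S)=E(S-1)-E(S),\quad E_\lambda(S)=E(S)+\lambda\hbar^2S(S+1).
\]

\begin{thm}\label{thm:aux}
Along a sequence of kind (I) or (II), $E(S_{\min})$ is bounded. For total spins $S$ with $\hbar S\to m$, the following hold.

(i) If $m=1$, then $S$ is eventually ordered.

(ii) Let $m<1$. Suppose that for some numbers $0\leq\lambda\to0$ and integers $r\geq1$,
\begin{equation}
E_\lambda(S)\leq E_\lambda(S')\qquad\text{for all } S'\leq S+r .
\label{locmin}
\end{equation}
Then $r$ does not tend to infinity, and the sequence is not special.

(iii) If $m<1$, $S\to\infty$, $E(S)$ is bounded and $\Delta(S)/\hbar^2\to\infty$, then $\Delta(S+1)/\hbar^2\to\infty$.
\end{thm}

We first deduce the main results from Theorem \ref{thm:aux}.

\medskip
{\em Proof of Theorems \ref{thm:box} and \ref{thm:graph}.}
If part (b) of either theorem fails, there is a special sequence of models, each having a spin $T$ that is not ordered. The minimum of $E$ over spins $\leq T$ is then attained at some $S<T$. This $S$ satisfies (\ref{locmin}) with $\lambda=0$ and $r=1$, and $S+1$ is not ordered. We may assume $\hbar S\to m$. By (i) we have $m<1$, which contradicts (ii).

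If part (a) fails, there is a sequence of models with spins $S$ that are not ordered and satisfy $S-S_{\min}\to\infty$. For boxes, either $L\to\infty$ along a subsequence, or the box may be taken fixed and $s\to\infty$. So the sequence is of kind (I) or (II). We may assume $\hbar S\to m$, and $m<1$ by (i).

There is an integer $r$ such that, with $\lambda=1/r$ and along a subsequence, every minimizer $T$ of $E_\lambda$ over spins $\leq S$ satisfies $T>S-r$. Otherwise, for $r=1,2,\dots$ we could select successively later models having a minimizer $T\leq S-r$. These minimizers would satisfy (\ref{locmin}) with $r\to\infty$ and $\lambda\to0$, contrary to (ii).

Fix this $r$ and such minimizers $T$. Since $\lambda>0$, the spin $T$ is ordered, and so $E(T)\leq E(S_{\min})$ is bounded. The inequality $E_\lambda(T)\leq E_\lambda(T-1)$ gives $\Delta(T)\geq2\lambda\hbar^2T$, and $T\to\infty$. We may assume that $S-T$ is constant. Applying (iii) that many times shows that $\Delta(T+1),\dots,\Delta(S)$ are eventually positive. Hence $S$ is ordered, a contradiction. \qed

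\medskip
The rest of this section proves Theorem \ref{thm:aux}.

\medskip
{\em Preliminaries.}
We realize the spin at $x$ on the symmetric subspace of $2s_x$ spins $\frac12$, its \emph{constituents}. Then $\bn_x$ is the average of their Pauli vectors $\bs_\alpha$. Let $\Pi_{\alpha\beta}$ be the singlet projection of two constituents, with $\Pi_{\alpha\alpha}=0$. Let $p_{xy}$ be the average of $4\Pi_{\alpha\beta}$ over $\alpha\in x$ and $\beta\in y$. On the physical space, $p_{xx}=0$ and $p_{xy}=1-\bn_x\cdot\bn_y$ for $x\neq y$. Moreover $\langle\phi,p_{xy}\phi\rangle=4\|\Pi_{\alpha\beta}\phi\|^2$ for any $\alpha\in x$ and $\beta\in y$.

The three singlet projections of three constituents vanish on the symmetric subspace. In the two-dimensional representation of the permutation group they project onto three unit vectors with sum zero. Therefore $\|\Pi_{\alpha\gamma}\phi\|\leq\|\Pi_{\alpha\beta}\phi\|+\|\Pi_{\beta\gamma}\phi\|$, and $\omega(p_{xy})^{1/2}$ obeys the triangle inequality in every state $\omega$.

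In case (I) it is convenient to unfold the box. Let $\ell=1$ for periodic and $\ell=2$ for free boundary conditions, and put $X=\prod_k\ZZ/\ell L_k\ZZ$. In the free case, $V$ is the quotient of $X$ by the reflections $x_k\mapsto1-x_k$. For $x\in X$, the operator $\bn_x$ is that of the corresponding site, and likewise for $p_{xy}$. Writing $\Av_x$ for the average over $X$, we have
\[
h=\sum_k\kappa_kh_k,\qquad \kappa_k=L^2/L_k^2\geq1,\qquad h_k=L_k^2\Av_xp_{x,x+e_k}.
\]
For $y\in X$, let $|y_k|$ be the distance of $y_k$ from $0$. The triangle inequality gives
\begin{equation}
\Av_x\omega(p_{x,x+y})\leq\Big(\sum_k\frac{|y_k|}{L_k}\,\omega(h_k)^{1/2}\Big)^2\leq\omega(h)\sum_k\frac{|y_k|^2}{L_k^2}.
\label{path}
\end{equation}
The operator $Y=\cS(\cS+1)-\bS_{\rm tot}^2=\sum_{\alpha,\beta}\Pi_{\alpha\beta}=\sum_{x,y}s_xs_yp_{xy}$ has the value $n(2\cS+1-n)$ at total spin $\cS-n$. Using (\ref{path}) in case (I), and the triangle inequality along paths in case (II), we obtain
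\begin{equation}
n\hbar\leq C\,E(\cS-n).
\label{lower}
\end{equation}

\medskip
{\em Proof of Theorem \ref{thm:aux}(i).}
We begin with an upper bound: for $1\leq n\leq c\,\cS$,
\begin{equation}
\min_{S'\leq\cS-n}E(S')\leq C_1n\hbar .
\label{upper}
\end{equation}
Take the product state in which spin $x$ is fully polarized at an angle $tf_x$ in a fixed plane, with $0<t\leq1$. Here $f_x=\cos(2\pi(x_1-\frac12)/L)$ in case (I), and $f$ is a fixed non-constant function with $|f|\leq1$ in case (II). Since $\langle\Pi_{\alpha\beta}\rangle=\frac12\sin^2(t(f_x-f_y)/2)$, we have $\langle h\rangle\leq Ct^2$ and $\langle Y\rangle\geq ct^2\cS^2$. Projections of disjoint pairs are uncorrelated, and the other covariances are at most $t^2/2$. So $Y$ has variance at most $Ct^2\cS^3$.

Choose $t^2=C'n\hbar$ with $C'$ large. By Chebyshev's inequality, $Y\geq3n\cS$ with probability at least $\frac12$, and on this event the total spin is at most $\cS-n$. Because $h\geq0$ commutes with $Y$, projecting onto the event at most doubles the energy. This proves (\ref{upper}).

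Next we show that, for $n\geq1$ and $S=\cS-n$,
\begin{equation}
E(S)\leq C_1n\hbar\ \text{ and }\ E(S+1)\geq E(S)\quad\Longrightarrow\quad n\hbar\geq c .
\label{dilute}
\end{equation}
Let $\psi$ be a normalized highest-weight eigenvector with spin $S$ and eigenvalue $\epsilon=E(H,S)$. Put $A_f=\sum_xf_xS_x^+$. This operator annihilates $\psi$ if $f$ is constant. We take $f$ to satisfy
\[
s_x^{-1}\sum_yJ_{xy}(f_x-f_y)=\eta f_x,\qquad\eta>0 .
\]

In case (II), we let $f$ run through the non-constant members of an eigenbasis that is orthogonal for the weights $s_x$, normalized by $\max|f|=1$. Then $\eta\geq c/s$.

In case (I), we use the functions $f_\xi$ obtained by averaging a plane wave $e^{-i\xi\cdot x}$ on $X$, with $\xi\neq0$, over the points that represent each site. They satisfy $s\eta=\sum_k4\sin^2(\xi_k/2)\geq4/L^2$.

In both cases $\epsilon\leq Cn\eta$, and $|f_y-f_x|^2\leq Cs\eta$ on every bond.

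The vector $\phi=A_f\psi$ is a highest-weight vector of spin $S+1$, or zero. Hence $\mathcal E:=\langle\phi,H\phi\rangle\geq\epsilon\|\phi\|^2$. Put $\nu_x=1-n_x^3$, and similarly $\nu_\alpha=1-\sigma_\alpha^3$. From $[H,A_f]=\sum_{\langle xy\rangle}J_{xy}(f_y-f_x)(n_x^+n_y^3-n_x^3n_y^+)$ we get
\[
(\epsilon-H)\phi=\eta\phi+\sum_{\langle xy\rangle}J_{xy}(f_y-f_x)R_{xy}\psi,\qquad R_{xy}=n_x^+\nu_y-\nu_xn_y^+ .
\]
The operator $R_{xy}$ is the average over constituents of $4(|{\uparrow\downarrow}\rangle-|{\downarrow\uparrow}\rangle)\langle{\downarrow\downarrow}|$. Thus
\[
|\langle\phi,R_{xy}\psi\rangle|\leq2\langle\phi,p_{xy}\phi\rangle^{1/2}\langle\psi,\nu_x\psi\rangle^{1/2}.
\]
Since $\sum_x\langle\psi,\nu_x\psi\rangle\leq n/s$, the Cauchy--Schwarz inequality gives, with $b^2=Cn\eta$,
\[
\eta\|\phi\|^2\leq\epsilon\|\phi\|^2-\mathcal E+b\sqrt{\mathcal E}\leq b\sqrt\epsilon\,\|\phi\|+b^2/4 .
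\]
It follows that $\|\phi\|^2\leq C(n\|\phi\|+n)$, and so
\begin{equation}
\|A_f\psi\|\leq Cn .
\label{nomode}
\end{equation}

In case (II), (\ref{nomode}) implies $\sum_x\|S_x^+\psi\|^2\leq Cn^2$. On the other hand, $S_x^-S_x^+=k(2s_x+1-k)$ when site $x$ carries $k$ down constituents, so this sum is at least $n(2s-n)$. Hence $n\geq cs$, which proves (\ref{dilute}).

In case (I), choose $\delta\leq1$ with $d\delta^2C_1\leq1$. Let $G$ be the density, with respect to $\Av$, of the difference of two independent uniform points of a block with sides $\lceil\delta L_k\rceil$. Then $G$ is supported in $\{|y_k|\leq\delta L_k\}$, and $0\leq G\leq G(0)\leq(2/\delta)^d$. Its Fourier coefficients $\hat G(\xi)$ are non-negative and sum to $G(0)$. With $\tau_\alpha=|{\uparrow}\rangle\langle{\downarrow}|_\alpha$, we have in the state $\psi$
\[
\operatorname{Re}\langle\tau_\alpha^*\tau_\beta\rangle\geq\tfrac14\langle\nu_\alpha+\nu_\beta-\nu_\alpha\nu_\beta\rangle-\langle\Pi_{\alpha\beta}\rangle,
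\]
with equality for $\alpha\neq\beta$. Average this over $x,z\in X$ with weight $G(x-z)$, and over $\alpha\in x$, $\beta\in z$. The mean of all the $\nu_\alpha$ acts on $\psi$ as $n\hbar$. Using (\ref{path}) for the last term, we find
\[
\frac{\hbar^2}4\sum_{\xi\neq0}\hat G(\xi)\|A_{f_\xi}\psi\|^2\geq\frac{n\hbar}2-\frac{G(0)}4(n\hbar)^2-\frac{d\delta^2}4C_1n\hbar .
\]
By (\ref{nomode}), the left side is at most $C(n\hbar)^2$. This proves (\ref{dilute}) in case (I).

Finally, let $S=\cS-n$ with $n\hbar\to0$, and let $S'=\cS-n'$ minimize $E$ over spins $\leq S-1$. By (\ref{upper}), $E(S')\leq C_1(n+1)\hbar\leq C_1n'\hbar$. By (\ref{lower}), $n'\hbar\to0$. So (\ref{dilute}) gives $E(S'+1)<E(S')$ eventually. The choice of $S'$ forces $S'+1=S$, and $S$ is ordered. \qed

\medskip
{\em The classical limit.}
In case (I) we may assume that $\kappa_k\to\infty$ for $k>d'$ and that $\kappa_k$ converges for $k\leq d'$. We denote the limits again by $\kappa_k$; note that $\kappa_1=1$. Let $\TT=(\RR/\ell\ZZ)^{d'}$, with normalized Lebesgue measure and the flat metric for which $\nabla f\cdot\nabla g=\sum_k\kappa_k\partial_kf\,\partial_kg$. We map $x\in X$ to the point $\hat x\in\TT$ with coordinates $(x_k-\frac12)/L_k$, $k\leq d'$.

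In the free case, a function on $\TT$ is \emph{even} if it is even in each coordinate. In the periodic case every function counts as even. A \emph{test function} is an even real trigonometric polynomial, scalar or $\RR^3$-valued, and we write $a_x=a(\hat x)$. The classical configurations form the set $\cM$ of even maps $u\in H^1(\TT;S^2)$. Their energy is $D(u)=\frac12\int|\nabla u|^2$.

In case (II) we may assume $\hbar s_x\to\rho_x>0$. Every function on $V$ is a test function, $\int f$ means $\sum_x\rho_xf_x$, and $\cM=(S^2)^V$.

For a vector-valued test function $a$, put $M(a)=\hbar\sum_{x\in V}a_x\cdot\bS_x$. In case (I) this equals $\Av_xa_x\cdot\bn_x$, an expression that sees only the even part of a general trigonometric polynomial $a$. The spin commutation relations give
\begin{equation}
[M(a),M(b)]=i\hbar M(a\times b),\quad[h,M(a)]=i\hbar\,j(a),\quad[M(b),[h,M(a)]]=\hbar^2q(a,b).
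\label{comm}
\end{equation}
Here, with $c_{xy}$ the couplings of $h$ and $\delta a=a_y-a_x$,
\begin{align*}
j(a)&=\sum_{\langle xy\rangle}c_{xy}\,\delta a\cdot(\bn_x\times\bn_y),\\
q(a,b)&=\sum_{\langle xy\rangle}c_{xy}\big\{(\delta a\times b_x)\cdot(\bn_x\times\bn_y)+(\delta a\times\bn_x)\cdot(\delta b\times\bn_y)\big\}.
\end{align*}
In case (II), let $\cJ_u(a)$ and $\cQ_u(a,b)$ be the same sums with $u_x$ in place of $\bn_x$. In case (I), put $\zeta=u\times\nabla u$ and
\[
\cJ_u(a)=\int\nabla a\cdot\zeta,\qquad\cQ_u(a,b)=\int\big\{(\nabla a\times b)\cdot\zeta+(\nabla a\times u)\cdot(\nabla b\times u)\big\},
\]
where the derivative indices are contracted with the metric.

A \emph{polynomial} will mean a fixed polynomial $W$ in finitely many of the operators $M(a)$. Replacing each $M(a)$ by $\int a\cdot u$ gives its classical value $W(u)$.

\begin{lem}\label{lem:limit}
Let the states $\omega$ be mixtures of unit vectors with uniformly bounded $\langle h\rangle$. Along a subsequence there is a probability measure $\mu$ on $\cM$ such that, for all polynomials $W,W'$ and test functions $a,b$,
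\[
\omega(W)\to\int W\,d\mu,\quad\omega(Wj(a)W')\to\int WW'\cJ_u(a)\,d\mu,\quad\omega(Wq(a,b)W')\to\int WW'\cQ_u(a,b)\,d\mu .
\]
In case (I), also $\int D\,d\mu\leq\lim\omega(h)$.
\end{lem}

{\em Proof.}
The $M(a)$ are linear in $a$, commute up to $O(\hbar)$, and satisfy $\limsup\|M(a)\|\leq\int|a|$. Modulo sequences that tend to zero in norm, they generate a separable commutative $C^*$-algebra. Its characters have the form $M(a)\mapsto\int a\cdot u$, with $u$ even and $|u|\leq1$. A limit point of $\omega$ is a probability measure $\mu$ on such $u$, and this gives the first limit. In case (II) we have $\bn_x^2\to1$, and $j,q$ are themselves polynomials with convergent coefficients, so the proof is complete.

In case (I), we may assume $\omega(h_k)\to\theta_k$; then $\theta_k=0$ for $k>d'$. Let $\Phi_N$ be the Fej\'er kernel of order $N$ on $\TT$. It is a non-negative trigonometric polynomial with mean one and second moment $O(1/N)$. Average the inequality $\bn_x\cdot\bn_z\geq1-p_{xz}$ with weight $\Phi_N(\hat z-\hat x-t)$ and use (\ref{path}). Taking the limit along the sequence, and then $N\to\infty$, we get
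\[
\int d\mu\int u(x)\cdot u(x+t)\,dx\geq1-\Big(\sum_{k\leq d'}|t_k|\,\theta_k^{1/2}\Big)^2 .
\]
For $t=0$ this shows that $|u|=1$ almost everywhere. Letting $t\to0$ along the $k$th axis and using Fatou's lemma gives $\frac12\int d\mu\int|\partial_ku|^2\leq\theta_k$. So $\mu$ is carried by $\cM$, and the energy bound holds.

Put $\|\phi\|_h^2=\|\phi\|^2+\langle\phi,h\phi\rangle$. For $\alpha\in x$ and $\beta\in y$ we have $\|[\Pi_{\alpha\beta},M(a)]\|\leq C\hbar|a_y-a_x|$. Hence every polynomial is uniformly bounded in the norm $\|\cdot\|_h$. We may therefore neglect operators whose matrix elements are small compared with $\|\phi\|_h\|\phi'\|_h$.

Write $A\boxtimes A'=\frac12(A\times A'-A'\times A)$. This is the usual cross product for commuting vectors, and $A\boxtimes A=0$. Since $\delta a=0$ when two neighbors in $X$ represent the same site, $j(a)$ and $q(a,b)$ are finite linear combinations, with convergent coefficients, of the operators
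\[
I=L_k\Av_x\,g(\hat x)\cdot(\bn_x\boxtimes\bn_y),\qquad I'=\Av_x\,g(\hat x)\,n_x^in_y^l,\qquad y=x+e_k .
\]
Here $k\leq d'$ and $g$ is a vector or scalar trigonometric polynomial. It suffices to show that these have the classical values $\int g\cdot(u\times\partial_ku)$ and $\int g\,u^iu^l$.

Let $\Av^N$ be the average over $x,z\in X$ with weight $\Phi_N(\hat x-\hat z)$. By (\ref{path}),
\begin{equation}
\Av^N\langle\phi,(p_{xy}+p_{xz}+p_{yz})\phi\rangle\leq C\varepsilon_N\|\phi\|_h^2,\qquad\varepsilon_N=N^{-1}+o(1).
\label{block}
\end{equation}
We also use that an operator $O$ which anticommutes with the transposition of $\alpha$ and $\beta$ satisfies $O=\Pi_{\alpha\beta}O+O\Pi_{\alpha\beta}$.

For $I$, take $\alpha\in x$, $\beta\in y$, $\gamma\in z$ and write
\[
\bs_\alpha\boxtimes\bs_\beta=\bs_\gamma\boxtimes(\bs_\beta-\bs_\alpha)+\Theta,\qquad\Theta=\bs_\alpha\boxtimes\bs_\beta+\bs_\beta\boxtimes\bs_\gamma+\bs_\gamma\boxtimes\bs_\alpha .
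\]
The Hermitian operator $\Theta$ vanishes if two indices coincide. Otherwise it anticommutes with all three transpositions. It then annihilates the symmetric subspace, because three spins $\frac12$ have no totally antisymmetric state. Thus $\|\Theta\phi\|\leq C(\|\Pi_{\alpha\beta}\phi\|+\|\Pi_{\alpha\gamma}\phi\|)$ and
\[
|\langle\phi,\Theta\phi'\rangle|\leq\|\Pi_{\alpha\beta}\phi\|\,\|\Theta\phi'\|+\|\Theta\phi\|\,\|\Pi_{\alpha\beta}\phi'\| .
\]
By (\ref{block}) and $L_k^2\Av_xp_{xy}\leq h$, the contribution of $\Theta$ to $\langle\phi,I\phi'\rangle$ is at most $C\varepsilon_N^{1/2}\|\phi\|_h\|\phi'\|_h$. What remains is $L_k\Av^Ng(\hat x)\cdot(\bn_z\boxtimes(\bn_y-\bn_x))$. After summation by parts in $x$, this is a quadratic polynomial with convergent coefficients. Its limiting classical value is $\int g\cdot(u_N\times\partial_ku)$, where $u_N=\Phi_N*u$.

For $I'$, the operator $\sigma_\alpha^i(\sigma_\beta^l-\sigma_\gamma^l)$ anticommutes with the transposition of $\beta$ and $\gamma$ unless $\alpha\in\{\beta,\gamma\}$. For fixed $N$ the exceptional terms have total weight $o(1)$. So we may replace $n_y^l$ by $n_z^l$, again with an error $C\varepsilon_N^{1/2}\|\phi\|_h\|\phi'\|_h$. This leaves a polynomial with limiting classical value $\int g\,u^iu_N^l$.

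Letting $N\to\infty$, with dominated convergence, finishes the proof. \qed

\medskip
{\em The classical variational problem.}
The next two lemmas concern case (I). For $0\leq m<1$ let
\[
e(m)=\min\Big\{D(u):u\in\cM,\ \Big|\int u\Big|\leq m\Big\}.
\]
The map that turns uniformly once around a great circle as $x_1$ runs through $[0,1]$ shows that $e(m)\leq2\pi^2$. The minimum is attained by compactness, and minimizers are not constant.

We need a way to adjust the mean of a configuration. Let $u\in\cM$ be non-constant. An $H^1$ map on $\TT$ cannot take exactly two values, so $u$ is not everywhere parallel to one axis. Hence there are test functions $a_i$ with $\int a_i\times u=\be_i$, where $\be_1,\be_2,\be_3$ is the standard basis. For a unit vector field $v$ and $w\in\RR^3$, let $v^w$ be obtained by rotating $v(x)$ with rotation vector $\sum_iw_ia_i(x)$. By the inverse function theorem, if $v$ is close to $u$ in $L^2$, any small shift $y$ of the mean $\int v$ is achieved by some $w$ with $|w|\leq2|y|$. For $v\in\cM$ of bounded energy,
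\begin{equation}
D(v^w)=D(v)+\sum_iw_i\cJ_v(a_i)+O(|w|^2).
\label{adjust}
\end{equation}
The same adjustment applies to lattice configurations of bounded energy, and changes their energy by $O(|w|)$.

\begin{lem}\label{lem:trial}
If $\hbar S\to m<1$, then $\limsup\min_{S'\leq S}E(S')\leq e(m)$.
\end{lem}

Taking $S=S_{\min}\leq\frac12$ shows that $E(S_{\min})$ is bounded. In case (II) this is obvious.

{\em Proof.}
Let $u$ be a minimizer and put $v_x=u(\hat x+t)$ for $x\in V$, where $t$ is uniformly distributed in the lattice cell centered at $0$. On average over $t$, the classical energy $\sum c_{xy}(1-v_x\cdot v_y)$ is at most $D(u)+o(1)$, and the step function $v$ tends to $u$ in $L^2$. Fix values of $t$ for which both statements hold. They remain true after adjusting the mean of $v$ by $o(1)$. Let $\Psi$ be the product state polarized along the adjusted $v$. Its energy $\langle h\rangle$ is the classical energy of $v$.

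If $m>0$, arrange that $|\int v|\leq\hbar S-\hbar^{1/4}$. In the state $\Psi$, the operator $\hbar^2\bS_{\rm tot}^2$ has mean $|\int v|^2+O(\hbar)$ and variance $O(\hbar)$. So the total spin is at most $S$ with probability $1-o(1)$, and the projection of $\Psi$ onto these spins has energy at most $e(m)+o(1)$.

If $m=0$, arrange that $\int v=0$, and project $\Psi$ onto spin $S_{\min}$. Let $P$ be the probability of this spin in $\Psi$. Let $P_{\alpha\beta}$ be its probability in the product state with the constituents $\alpha,\beta$ removed. The vector $\Pi_{\alpha\beta}\Psi$ is a multiple of a singlet tensored with the latter state. So the projection multiplies $\langle\Pi_{\alpha\beta}\rangle$ by $P_{\alpha\beta}/P$, and it suffices to show that this ratio tends to $1$ uniformly.

Write elements of ${\rm SU}(2)$ as $g=\cos\vartheta+i\sin\vartheta\,(o\cdot\bs)$ with $|o|=1$, and let $\chi$ be the character of spin $S_{\min}$. Then
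\[
P=(2S_{\min}+1)\int\chi(g)\prod_\gamma\big(\cos\vartheta+i\sin\vartheta\;o\cdot v_\gamma\big)\,dg ,
\]
and $P_{\alpha\beta}$ is the same integral with two factors omitted. The integrands are invariant under $g\mapsto-g$, so we may restrict to $\vartheta\leq\pi/2$. Each factor has squared modulus $1-\sin^2\vartheta\,|o\times v_\gamma|^2$, and $\int|o\times u|^2\geq c$ for all $o$. Both products are therefore bounded by $e^{-c\cS\vartheta^2}$. Substitute $y=(2\cS)^{1/2}\vartheta o$. Since $\sum_\gamma v_\gamma=0$, both products converge pointwise to $\exp(-\frac12\int|y\times u|^2)$, for any choice of the pairs $\alpha,\beta$. Dominated convergence gives $P_{\alpha\beta}/P\to1$. \qed

\begin{lem}\label{lem:rigid}
Let $m<1$, and let $u$ be a minimizer for $e(m)$ with $\cJ_u=0$. Then $\cQ_u(a,a)<0$ for some test function $a$. For free boundary conditions and $d'\leq2$, no such $u$ exists.
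\end{lem}

{\em Proof.}
Since $u$ is even, $\cJ_u=0$ means that $\operatorname{div}\zeta=0$ on $\TT$. This is the weak form of the harmonic map equation \cite{Hel}. Write $\nabla u=g_1t_1+g_2t_2$ in an orthonormal tangent frame $t_1$, $t_2=u\times t_1$. Call $u$ \emph{conformal} if $|g_1|=|g_2|$ and $g_1\cdot g_2=0$ almost everywhere.

We first show that $u$ is conformal if $\cQ_u(a,a)\geq0$ for all test functions. By Fej\'er approximation, this inequality extends to all even $a\in H^1\cap L^\infty$. The form is symmetric, because $\cQ_u(a,b)-\cQ_u(b,a)=\int\nabla(a\times b)\cdot\zeta=0$. For the fields $b_i=u\times\be_i$ one computes
\[
\cQ_u(a,b_i)=-\int\nabla a\cdot(\zeta^iu+u^i\zeta),\qquad\cQ_u(b_i,b_i)=\int\big\{(u^i)^2|\nabla u|^2-|\zeta^i|^2\big\}.
\]
The three numbers $\cQ_u(b_i,b_i)$ are non-negative and sum to zero. By the Cauchy--Schwarz inequality, $\cQ_u(a,b_i)=0$ for all $a$. Take $a=f\be_l$, and test $\operatorname{div}\zeta=0$ against $fu^i$ and $fu^l$. This gives
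\[
\nabla u^l\cdot\zeta^i+\nabla u^i\cdot\zeta^l=0\quad\text{almost everywhere.}
\]
Since $\zeta=g_1t_2-g_2t_1$, the $t_1t_1$ and $t_1t_2$ components of this tensor identity say that $u$ is conformal.

It remains to show that $u$ cannot be conformal, and that it would have to be conformal in the free case with $d'\leq2$.

Consider periodic boundary conditions. The Poincar\'e inequality gives $D(u)\geq2\pi^2(1-m^2)$. Equality is attained by a map that turns uniformly around a circle at height $m$. So the minimizer $u$ is a constant plus a first eigenfunction, that is,
\[
u=u_0+\sum_k\big(y_k\cos2\pi x_k+y_k'\sin2\pi x_k\big),\qquad y_k,y_k'\in\RR^3 .
\]
Compare Fourier coefficients in $|u|^2=1$. This shows that $y_k$ and $y_k'$ are orthogonal and of equal length, and that the planes belonging to different $k$ are mutually orthogonal. In $\RR^3$ only one $k$ can occur. Thus $\nabla u$ has rank one, and $u$ is not conformal.

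Now consider free boundary conditions. If $d'=1$, then $\zeta$ is constant and odd, hence zero, and $u$ is constant. This is impossible, so let $d'\geq2$.

Let $u_t$ be the composition of $u$ with the flow of a smooth vector field that commutes with the reflections. Then $u_t\in\cM$, $u_t\to u$ in $H^1$, and $\int u_t-\int u=O(t)$. By (\ref{adjust}) and $\cJ_{u_t}(a_i)\to0$, restoring the mean costs energy $o(t)$. Minimality gives $\frac d{dt}D(u_t)=0$ at $t=0$. Averaging over reflections extends this to all vector fields, so $u$ is a stationary harmonic map.

We use Evans' theorem \cite{Evans}: a stationary weakly harmonic map from a domain in $\RR^{d'}$ into a sphere is smooth outside a closed set of vanishing $(d'-2)$-dimensional Hausdorff measure. Where it is smooth it is real analytic \cite{Morrey}. The regular set of $u$ is therefore connected, and it meets each hyperplane $x_k=0$. Rescale the coordinates so that all $\kappa_k=1$.

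If $d'=2$, the singular set is empty. The Hopf differential $|\partial_1u|^2-|\partial_2u|^2-2i\,\partial_1u\cdot\partial_2u$ is holomorphic on the torus, hence constant. It vanishes at the origin, because $u$ is even. So $u$ is conformal.

Finally, suppose $u$ is conformal, for any $d'\geq2$. Near a regular point of the hyperplane $x_k=0$, let $z$ be the composition of $u$ with a stereographic projection to $\mathbb C$. Conformality reads $\nabla z\cdot\nabla z=0$, with the bilinear product. The harmonic map equation $\nabla^2z=2\bar z\,(\nabla z\cdot\nabla z)/(1+|z|^2)$ then shows that $z$ is a harmonic function.

Let $Z$ be the Hessian matrix of $z$. Differentiating $\nabla z\cdot\nabla z=0$ twice gives $(\nabla z\cdot\nabla)Z=-Z^2$, and hence
\[
(\nabla z\cdot\nabla)\operatorname{tr}Z^p=-p\operatorname{tr}Z^{p+1}.
\]
As $\operatorname{tr}Z=0$, all these traces vanish, and $Z$ is nilpotent. On the hyperplane, evenness gives $\partial_kz=0$. There $e_k$ is an eigenvector of $Z$ with eigenvalue $\partial_k^2z$, so $\partial_k^2z=0$ as well. The harmonic function $\partial_kz$ thus has zero Cauchy data and vanishes nearby. By analyticity, $\partial_ku=0$ on the whole regular set. This holds for every $k$, so $u$ is constant, a contradiction. \qed

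\medskip
{\em Double commutators.}
We return to both cases. Let $\omega$ be a mixture of eigenvectors with spin $S$ and bounded energy $E(S)$, where $\hbar S\to m<1$. Let $\mu$ be given by Lemma \ref{lem:limit}. Since $\hbar^2\bS_{\rm tot}^2=\sum_iM(\be_i)^2$, we have $|\int u|=m$ almost surely. For $\lambda\to0$ put
\[
K=h+\lambda\hbar^2\bS_{\rm tot}^2-E_\lambda(S).
\]
This operator annihilates the support of $\omega$.

We identify a real polynomial $F$ in the variables $\int a_i\cdot u$ with the Hermitian operator obtained by symmetrizing all products of the $M(a_i)$. A polynomial of degree $p$ changes the total spin by at most $p$. A \emph{vector polynomial} is a triple $(F^1,F^2,F^3)$ that transforms as a vector under rotations. It changes the total spin by at most one, whatever its degree.

We have $2\omega(FKF)=\omega([F,[K,F]])$. Expand the right side by the Leibniz rule and (\ref{comm}). The part proportional to $\lambda$ is $O(\lambda\hbar^2)$. The rest is $\hbar^2$ times a finite sum of terms $Wq(a_i,a_l)W'$ and $Wj(a_i)W'$. By Lemma \ref{lem:limit},
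\begin{equation}
2\hbar^{-2}\omega(FKF)\to\int\Big\{\cQ_u(dF,dF)+\sum_iW_i(u)\cJ_u(a_i)\Big\}\,d\mu ,
\label{double}
\end{equation}
where $dF=\sum_i\partial_iF(u)\,a_i$ and the $W_i$ are polynomials.

We will use one explicit example. Suppose, in case (II), that $\mu$ is carried by collinear configurations. These have the form $u_x=f_xo$, with a unit vector $o$ and signs $f_x=\pm1$. On them $\cJ_u=0$ and $\cQ_u(a,b)=\sum J_{xy}(\delta a\times u_x)\cdot(\delta b\times u_y)$. Fix a sign pattern $f$ that occurs with positive probability. It is not constant, since $m<1$. Define
\begin{equation}
F^i=\chi(u)\int fu^i,\qquad\chi(u)=\prod_{\langle xy\rangle}\tfrac12(1+f_xf_y\,u_x\cdot u_y).
\label{collinear}
\end{equation}
The function $\chi$ equals $1$ on the patterns $\pm f$ and $0$ on all other collinear configurations. Its gradient $d\chi$ is parallel to $o$ at every site, so it drops out of $\cQ_u$. Therefore
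\begin{equation}
\cQ_u(dF^i,dF^i)=-4\chi^2\,|\be_i\times o|^2\sum_{\langle xy\rangle:\,f_x\neq f_y}J_{xy}.
\label{negative}
\end{equation}

\medskip
{\em Proof of Theorem \ref{thm:aux}(ii).}
Let $\omega$ be the uniform mixture over a multiplet with spin $S$ and energy $E(S)$. By (\ref{locmin}), $K\geq0$ on all spins $\leq S+r$, and $E(S)\leq E(S')+2\lambda$ for $S'\leq S$. In case (I), Lemma \ref{lem:trial} gives $\limsup E(S)\leq e(m)$. So $\int D\,d\mu\leq e(m)$, and almost every $u$ is a minimizer for $e(m)$. In both cases $\mu$ is rotation invariant.

Since $r\geq1$, the form $(F,F')=\sum_i\omega(F^iKF'^{\,i})$ is positive semidefinite on vector polynomials. By (\ref{double}) and the Cauchy--Schwarz inequality, $(F,F')=O(\hbar^2)$. Take $F'^{\,i}=M(f\be_i)$ with a scalar test function $f$. Then
\[
(F,F')=\sum_i\omega(F^i[K,F'^{\,i}])=i\hbar\sum_i\omega\big(F^i\,j(f\be_i)\big)+O(\lambda\hbar).
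\]
Dividing by $\hbar$, we obtain $\sum_i\int F^i(u)\,\cJ_u(f\be_i)\,d\mu=0$. The same holds for an arbitrary triple of polynomials: averaging over rotations turns it into a vector polynomial without changing the integral. Polynomials are dense, and countably many $f$ suffice. Hence
\[
\cJ_u=0\quad\text{for $\mu$-almost every $u$.}
\]

Suppose the sequence is special. In case (I) we have $d'\leq2$, which contradicts Lemma \ref{lem:rigid}. On a tree, let $a$ be constant on one side of a bond $\langle xy\rangle$ and zero on the other. Then $\cJ_u(a)=0$ gives $u_x\times u_y=0$, so almost every $u$ is collinear. By (\ref{double}) and (\ref{negative}), the vector polynomial (\ref{collinear}) eventually has $(F,F)<0$. This is again a contradiction.

Suppose next that $r\to\infty$. For every real polynomial $F$ we eventually have $\omega(FKF)\geq0$, so (\ref{double}) gives $\int\cQ_u(dF,dF)\,d\mu\geq0$. By $C^1$ approximation, this extends to smooth functions of finitely many variables $\int a_i\cdot u$. Apply it to $W\cos(t\int a\cdot u)$ and $W\sin(t\int a\cdot u)$, with $W$ a real polynomial, and add the results:
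\[
\int\big\{t^2W^2\cQ_u(a,a)+\cQ_u(dW,dW)\big\}\,d\mu\geq0 .
\]
Let $t\to\infty$. As $W$ is arbitrary, $\cQ_u(a,a)\geq0$ almost surely. Using a countable dense set of test functions, we conclude that almost every $u$ satisfies $\cQ_u(a,a)\geq0$ for all $a$.

In case (I) this contradicts Lemma \ref{lem:rigid}. In case (II), take $b_i=u\times\be_i$. For a bond with $u_x\cdot u_y=\cos\theta$, the two terms of $\cQ_u(b_i,b_i)$, summed over $i$, contribute $-\sin^2\theta$ and $4(1-\cos\theta)\cos\theta-\sin^2\theta$. Thus
\[
0\leq\sum_i\cQ_u(b_i,b_i)=-2\sum_{\langle xy\rangle}J_{xy}(1-u_x\cdot u_y)^2 .
\]
So $u$ is constant, which contradicts $m<1$. \qed

\medskip
{\em Proof of Theorem \ref{thm:aux}(iii).}
It suffices to prove the conclusion along some subsequence of any given subsequence. Let $\omega$ be given by a highest-weight eigenvector $\psi$ with spin $S$ and energy $E(S)$, and take $\lambda=0$. For a vector polynomial $F$, put $F^\pm=F^1\pm iF^2$.

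The vector $F^+\psi$ has spin $S+1$. Write $F^-\psi=\phi_1+\phi_0+\phi_{-1}$, where $\phi_k$ has spin $S+k$. We have $S_{\rm tot}^+F^-\psi=2F^3\psi$. On vectors with $S^3_{\rm tot}=S-1$ and spin at least $S$, we also have $S_{\rm tot}^-S_{\rm tot}^+\geq2S$. Hence $\|\phi_1+\phi_0\|^2=O(1/S)$. The definition of $E$ gives
\begin{align}
2\sum_{i=1,2}\omega(F^iKF^i)&=\langle F^+\psi,KF^+\psi\rangle+\langle F^-\psi,KF^-\psi\rangle\nonumber\\
&\geq\Delta(S)\,\|\phi_{-1}\|^2-\Delta(S+1)\big(\|F^+\psi\|^2+\|\phi_1\|^2\big).
\label{sumrule}
\end{align}
By (\ref{double}), the left side is $O(\hbar^2)$.

Suppose $\mu$ is not carried by configurations that are everywhere parallel to the third axis. Then there is a test function $f$ such that, for $F^i=M(f\be_i)$, the norm $\|F^-\psi\|$ has a positive limit. The same is true of $\|\phi_{-1}\|$. The coefficient of $\Delta(S+1)$ in (\ref{sumrule}) is bounded and $\Delta(S)/\hbar^2\to\infty$. Therefore $\Delta(S+1)/\hbar^2\to\infty$.

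The remaining possibility does not arise in case (I), because $u$ would then be constant. In case (II), use the vector polynomial (\ref{collinear}), for which now $o=\pm\be_3$. By (\ref{negative}), the left side of (\ref{sumrule}) is eventually at most $-c\hbar^2$, while $\|F^\pm\psi\|\to0$. Since $\Delta(S)\geq0$ eventually, we again get $\Delta(S+1)/\hbar^2\to\infty$. \qed

\section{Extensions and Discussion}

The statement one would most like is strict FOEL on every free box in every dimension. We fall short of it in two ways.

First, the constants $L_0$ and $S_0$ come from compactness and are not explicit. Some condition on the size is needed for strict ordering, since the $2\times2$ square with $s=\frac12$ has $E(H,0)=E(H,1)$ \cite{SST}. We do not know whether the non-strict ordering holds on all small rectangles.

Second, if a free box has three comparable longest sides, the spins $S<S_0$ remain undecided. We expect, but have not proved, that the classical minimizer with zero mean in a three-dimensional cube is a harmonic map with a point singularity. The first-order argument used for part (b) would then not apply, and the lowest few levels would depend on finer properties of that map.

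For periodic boxes, the numerical results of \cite{HST} suggest that on even rings only the singlet is out of order. Theorem \ref{thm:box}(a) confines all violations to boundedly many levels, but does not determine the threshold. We also leave open whether the constant in Theorem \ref{thm:graph}(a) can be chosen independently of the graph. For inhomogeneous chains with small spins, our results do not supersede the theorem of \cite{NS}.

We close with two consequences. For $s=\frac12$, the Hamiltonian is a multiple of the generator of the symmetric exclusion process, and spin $\cS-n$ corresponds to the representation $[|V|-n,n]$ of the symmetric group. Theorem \ref{thm:box}(b) says that, on large rectangles, the slowest relaxation rate in this representation increases strictly with $n$ over the entire range $0\leq n\leq|V|/2$.

Also, the procedure proposed in \cite{NS} for finding the low-lying spectrum is now justified on boxes in every dimension. One diagonalizes $H$ at spins $\cS,\cS-1,\dots$ and stops at the first $S$ for which $E(H,S)$ exceeds a given energy. If $S\geq S_0$, no eigenvalue below that energy has been missed.

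\begin{thebibliography}{99}
\bibitem{LM} E. Lieb and D. Mattis, J. Math. Phys. {\bf 3}, 749 (1962).
\bibitem{NS} B. Nachtergaele and S. Starr, {\em A ferromagnetic Lieb-Mattis theorem}, Phys. Rev. Lett. {\bf 94}, 057206 (2005); arXiv:math-ph/0408020.
\bibitem{NSS04} B. Nachtergaele, W. Spitzer and S. Starr, J. Stat. Phys. {\bf 116}, 719 (2004).
\bibitem{Men} J. R. G. Mendon\c{c}a, {\em Exact eigenspectrum of the symmetric simple exclusion process on the complete, complete bipartite, and related graphs}, arXiv:1207.4106.
\bibitem{CLR} P. Caputo, T. M. Liggett and T. Richthammer, J. Amer. Math. Soc. {\bf 23}, 831 (2010).
\bibitem{NSS15} B. Nachtergaele, W. Spitzer and S. Starr, {\em Asymptotic ferromagnetic ordering of energy levels for the Heisenberg model on large boxes}, arXiv:1509.00907.
\bibitem{Alon} G. Alon, {\em Spectral comparison on Specht modules and mixing of the interchange process}, arXiv:2610.22151.
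\bibitem{SST} W. Spitzer, S. Starr and L. Tran, {\em Counterexamples to ferromagnetic ordering of energy levels}, arXiv:1107.1266.
\bibitem{HST} D. Heson, S. Starr and J. Thornton, {\em Violation of ferromagnetic ordering of energy levels in spin rings for the singlet}, arXiv:2307.12773.
\bibitem{CGS} M. Correggi, A. Giuliani and R. Seiringer, Commun. Math. Phys. {\bf 339}, 279 (2015).
\bibitem{Xin} Y. L. Xin, Duke Math. J. {\bf 47}, 609 (1980).
\bibitem{Leung} P. F. Leung, {\em On the stability of harmonic maps}, in Lecture Notes in Mathematics {\bf 949} (Springer, 1982).
\bibitem{BBB} D. Burns, F. Burstall and P. de Bartolomeis, J. Differential Geom. {\bf 30}, 579 (1989).
\bibitem{Chen} J. Chen, {\em Stable harmonic maps into $S^2$}, in Geometry and Global Analysis (Tohoku University, Sendai, 1993).
\bibitem{Lem} L. Lemaire, J. Differential Geom. {\bf 13}, 51 (1978).
\bibitem{Hel} F. H\'elein, {\em Harmonic Maps, Conservation Laws and Moving Frames}, 2nd ed. (Cambridge University Press, 2002).
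\bibitem{Evans} L. C. Evans, {\em Partial regularity for stationary harmonic maps into spheres}, Arch. Rational Mech. Anal. {\bf 116}, 101 (1991).
\bibitem{Morrey} C. B. Morrey, Amer. J. Math. {\bf 80}, 198 (1958).
\end{thebibliography}

\end{document}
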